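\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coroll}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\veps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\dd}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Op}{Op}
\allowdisplaybreaks

\title{\textsc{\Large\textbf{Highly rotating viscous fluids with variable\\ rotation axis: global regularity for large data}}}
\author{Claude}
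\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\subsubsection*{Abstract}
{\small We consider the three-dimensional incompressible Navier-Stokes equations in a periodic box, with Coriolis force $\veps^{-1}B(x)\times u$. The rotation vector $B$ is an arbitrary smooth field without zeros. We prove that arbitrarily large, ill-prepared initial data generate global smooth solutions once the Rossby number $\veps$ is small enough. This extends the theorem of Babin, Mahalov and Nicolaenko from constant to variable rotation, with no symmetry, non-resonance or spectral assumption. The proof shows that, up to the frequency $\veps^{-1/3}$, the flow obeys the space-time estimates of a planar flow. The point spectrum of the Coriolis operator is then handled by almost periodicity, and its continuous spectrum by a refinement of the Strichartz estimates in the spirit of the RAGE theorem.}

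\paragraph*{2020 Mathematics Subject Classification:}{\small 35Q35 (primary); 35B25, 35B65, 35S30, 76D03, 76U05 (secondary).}

\paragraph*{Keywords:}{\small rotating fluids; variable rotation axis; low Rossby number; global regularity; Strichartz estimates; RAGE theorem.}

\section{Introduction}

This paper deals with the three-dimensional Navier-Stokes-Coriolis system
\begin{equation}\label{eq:NSC}
\begin{cases}
\dd_tu+u\cdot\nabla u-\nu\Delta u+\dfrac1\veps\,B(x)\times u+\nabla\varpi=0\\[1ex]
\dive u=0\,.
\end{cases}
\end{equation}
The unknowns are the velocity $u$ and the pressure $\varpi$. The viscosity $\nu>0$ is fixed, and the Rossby number $\veps$ is small. The rotation vector $B$ may change both its length and its direction from point to point.

The customary choice $B=e^3$ is only a local approximation, since the Coriolis force on the Earth depends on the latitude. Fanelli's study \cite{F1} of rotating capillary fluids, which is our starting point, names this dependence among the effects that it leaves out.

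For constant $B$, the theory of fast rotation has two halves, both presented in \cite{CDGG}. The first is asymptotic: weak solutions converge to a planar flow, as the Taylor-Proudman theorem predicts. Compressible versions were obtained by Feireisl, Gallagher and Novotn\'y \cite{FGN} and, with capillarity, in \cite{F1}, by means of the RAGE theorem. The second half says that fast rotation prevents singularities: every smooth datum, however large, generates a global smooth solution when $\veps$ is small. In periodic boxes this is due to Babin, Mahalov and Nicolaenko \cite{BMN1,BMN2}, who count the resonant triples of Fourier modes; see also \cite{G}. In the whole space it is due to Chemin, Desjardins, Gallagher and Grenier \cite{CDGG}, who use dispersion. Refinements can be found in \cite{IT,KLT} and, recently, in \cite{FWW}.

The first half has been extended to variable rotation. Gallagher and Saint-Raymond \cite{GSR} identified the weak limit of \eqref{eq:NSC} for $B=b(x^1,x^2)e^3$ by compensated compactness, and Fanelli \cite{F2} treated the Navier-Stokes-Korteweg system. On the second half, the closest work we know is that of Majdoub and Paicu \cite{MP}. They also take $B$ vertical and independent of $x^3$. They obtain global solutions for small data and, when $b$ depends on a single horizontal variable, a lifespan independent of $\veps$ for large data. To our knowledge, global regularity for general large data has not been proved for any non-constant smooth $B$.

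There are two obstacles. First, the Coriolis term is no longer skew-symmetric in $H^s$, so the standard estimates lose a factor $e^{Ct/\veps}$. Indeed, waves governed by an operator of order zero with variable coefficients can carry energy to small scales, as shown for internal waves in \cite{CSR}. Second, the spectrum of the Coriolis operator is unknown. There are no explicit resonances to count, and on a compact domain the waves cannot escape to infinity.

\medbreak
We prove global regularity for large data in a periodic box, for \emph{every} smooth field $B$ without zeros (Theorem \ref{th:main}). We do not identify a limit system. The argument has three steps.

Refraction and viscosity balance at the frequency $K=\veps^{-1/3}$. We work in Sobolev spaces scaled at this frequency, where the linear estimates are uniform in $\veps$. A wave of frequency $k$ travels a distance of order one in a time $k\veps$, and it disperses meanwhile. For $k\le K$, this gains on average exactly what separates the Sobolev inequalities of dimension three from those of dimension two. So the energy becomes a critical quantity, and the only danger is a concentration of energy at frequencies of order $K$ or higher.

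For data in the point spectral subspace, we exclude this concentration by comparing the solution with its own time translates. The linear motion is almost periodic, and a stability estimate transfers the almost periods to the non-linear solution. Energy present at frequency $K$ would then reappear many times, and would be dissipated more often than the energy balance allows.

For data in the continuous spectral subspace, energy may really reach the frequency $K$. We show that a wave can saturate the two-dimensional estimates, on average in time, only if its spectral measure is concentrated near a point. Hence this part of the solution evolves linearly until it is dissipated.

Several tools are borrowed. Strichartz estimates on time intervals adapted to the frequency go back to Bahouri and Chemin \cite{BC} and to Burq, G\'erard and Tzvetkov \cite{BGT}. Their combination with energy estimates follows Koch and Tzvetkov \cite{KT}. The splitting into point and continuous spectrum is used for rotating fluids in \cite{FGN,F1}, and for enhanced dissipation in \cite{CKRZ}. We treat neither compressible fluids, nor boundary layers, nor fields $B$ with zeros, and our threshold on $\veps$ is not explicit.

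\medbreak
The paper is arranged as follows. Section \ref{s:results} contains the assumptions and the statements. Section \ref{s:bounds} establishes the uniform bounds and the stability estimate. Data in the point spectral subspace are treated in Section \ref{s:point}, general data in Section \ref{s:general}, and large times in Section \ref{s:large}. The appendix collects the tools from Fourier and semiclassical analysis.

\section{Main hypotheses and results}\label{s:results}

\subsection{Working setting and main assumptions}

The domain is a flat torus $\Omega=\R^3/\Gamma$, with arbitrary periods. Our only hypothesis on the rotation is
\begin{equation}\label{hyp:B}
B\in C^\infty(\Omega;\R^3)\,,\qquad B(x)\neq0\quad\mbox{for all }x\in\Omega\,.
\end{equation}
Rescaling $t$, $u$ and $\veps$, we take $\nu=1$, and we always suppose $0<\veps\le1$.

We write $\|\cdot\|$ and $\lan\cdot,\cdot\ran$ for the norm and scalar product of $L^2(\Omega)$, and $\|\cdot\|_p$ for the norm of $L^p(\Omega)$. Let $H$ be the space of divergence-free fields in $L^2$, constants included, and let $\PP$ be the orthogonal projection onto $H$. The \emph{Coriolis operator}
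\[
\A f:=\PP(B\times f)
\]
is bounded and skew-adjoint on $H$, and it is bounded on every $H\cap H^s$. System \eqref{eq:NSC} reads
\begin{equation}\label{eq:NS}
\dd_tu+\veps^{-1}\A u-\Delta u+\PP\dive(u\otimes u)=0\,,\qquad u_{|t=0}=u_0\,.
\end{equation}
On the complexification of $H$, the operator $G:=i\A$ is self-adjoint. We have the orthogonal splitting
\[
H=H_{\rm p}\oplus H_{\rm c}\,,
\]
where $H_{\rm p}$ consists of the real fields in the closed span of the eigenvectors of $G$. The spectral measure of an element of $H_{\rm c}$ has no atoms. We assume nothing about these two spaces, nor about the regularity of the eigenvectors.

\subsection{Strong solutions}

At fixed $\veps$, the Coriolis term is a bounded perturbation and the classical theory applies (see e.g. \cite{BCD,CDGG}). For $u_0\in H\cap H^s$, with $s>1/2$, there is a unique maximal \emph{strong solution}
\[
u\in C([0,T^*[\,;H^s)\cap L^2_{\rm loc}([0,T^*[\,;H^{s+1})\,.
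\]
It is smooth for $t>0$, and it can be continued as long as its $H^s$ norm stays bounded. It coincides on $[0,T^*[$ with every Leray solution having the same datum, and
\begin{equation}\label{eq:energy}
\|u(t)\|^2+2\int_0^t\|\nabla u\|^2\,dt'=\|u_0\|^2\,.
\end{equation}
We call it \emph{global} if $T^*=+\infty$.

\subsection{Main results}

\begin{thm}\label{th:main}
Assume \eqref{hyp:B}, and let $\mathcal K$ be a compact subset of $H$. There exists $\eta>0$ such that the strong solution of \eqref{eq:NS} is global whenever
\[
\veps\le\eta\,,\qquad {\rm dist}_{L^2}(u_0,\mathcal K)\le\eta\,,\qquad \veps\,\|u_0\|_{H^3}\le\eta\,.
\]
\end{thm}

The data may thus be unbounded in the critical space $H^{1/2}$ as $\veps\to0$. For bounded families we obtain the following statement.

\begin{coroll}\label{c:main}
Assume \eqref{hyp:B}, and let $s>1$ and $R>0$. There exists $\veps_0>0$ such that, for all $\veps\le\veps_0$ and all $u_0\in H$ with $\|u_0\|_{H^s}\le R$, the strong solution of \eqref{eq:NS} is global. In particular, the Leray solution is unique and smooth for $t>0$.
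\end{coroll}

\begin{rem}
The corollary covers the slab $\mathbb T^2\times\,]0,1[\,$ with complete slip boundary conditions and $B=b(x^1,x^2)e^3$, where $b$ is any smooth function without zeros. As in \cite{F1}, one extends $(u^1,u^2)$ evenly and $u^3$ oddly in $x^3$. This extension preserves the equations, and it preserves $H^s$ for $1<s<3/2$.
\end{rem}

Our second theorem describes the solutions. We set
\[
K:=\veps^{-1/3}\,,\qquad \Pi:=\chi(D/K)\,,
\]
where $\chi$ is the cut-off function fixed in the appendix.

\begin{thm}\label{th:structure}
Assume \eqref{hyp:B}. Consider a sequence $\veps\to0$ and data $u_{0,\veps}\in H\cap H^3$ such that
\begin{equation}\label{hyp:data}
u_{0,\veps}\longrightarrow f_{\rm p}+f_{\rm c}\quad\mbox{in }L^2\,,\qquad \veps\,\|u_{0,\veps}\|_{H^3}\longrightarrow0\,,
\end{equation}
with $f_{\rm p}\in H_{\rm p}$ and $f_{\rm c}\in H_{\rm c}$. Let $u_\veps$ and $U_\veps$ be the strong solutions of \eqref{eq:NS} with data $u_{0,\veps}$ and $\Pi f_{\rm p}$. Let $v_\veps$ solve
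\begin{equation}\label{eq:v}
\dd_tv_\veps+\veps^{-1}\A v_\veps-\Delta v_\veps=0\,,\qquad v_\veps(0)=\Pi f_{\rm c}\,.
\end{equation}
Then, for every $T>0$, these solutions exist on $[0,T]$ for small $\veps$, and:
\begin{itemize}
\item[(a)] $u_\veps-U_\veps-v_\veps\to0$ in $L^\infty([0,T];L^2)\cap L^2([0,T];H^1)$;
\item[(b)] $v_\veps\to0$ in $L^2([0,T];L^2)$, and $\veps^{1/3}\nabla U_\veps\to0$ in $L^\infty([0,T];L^2)$;
\item[(c)] $\limsup_{\veps\to0}\|u_\veps\|_{L^3([0,T];L^6)}$ is bounded by a constant depending only on $B$, $\Omega$, $T$ and $\|f_{\rm p}+f_{\rm c}\|$.
\end{itemize}
\end{thm}

The bound in (c) is the one which the energy gives for planar flows. In three dimensions the energy alone gives $L^2([0,T];L^6)$.

\section{Preliminaries and uniform bounds}\label{s:bounds}

Fix $T\ge1$, and let $I=[t_0,t_1]$ be an interval of length at most $T$. The constants implied by $\lesssim$ may depend on $B$, $\Omega$, $T$ and on the number of derivatives, but not on $\veps$ or $I$. We write $L^q_IL^p=L^q(I;L^p(\Omega))$.

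We use the scaled gradient $\Lambda:=K^{-1}\nabla$, and the norms
\[
|z|_m^2:=\sum_{i\le m}\|\Lambda^iz\|^2\,,\qquad [F]_m^2:=\int_I|F|_m^2\,dt\,,\qquad E_m(z):=\sup_I|z|_m+[z]_m+[\nabla z]_m\,.
\]
For $m\ge2$ we also define
\[
S_m(z):=\sum_{i\le m-2}\|\Lambda^iz\|_{L^3_IL^6}\,,\qquad S'_m(z):=\sum_{i\le m-1}\|\Lambda^iz\|_{L^6_IL^3}\,,\qquad X_m:=E_m+S_m\,.
\]
The letters $j,k$ denote dyadic frequencies $1,2,4,\dots$, and $z_k=P_kz$ are the Littlewood-Paley blocks of $z$. We set
\[
\mu_k:=k/K\,,\qquad\mbox{so that}\qquad \mu_k^3=\veps k^3\,.
\]

\subsection{Energy estimates}

\begin{lemma}\label{l:energy}
Let $m=0$ or $m\ge2$, and let $z(t)\in H$ solve $\dd_tz+\veps^{-1}\A z-\Delta z=N$ on $I$. Then
\begin{equation}\label{est:energy}
E_m(z)^2\lesssim|z(t_0)|_m^2+\int_I|\lan N,z\ran|\,dt+\int_I|\lan\Lambda^mN,\Lambda^mz\ran|\,dt\,.
\end{equation}
In particular, $E_m(z)\lesssim|z(t_0)|_m+[F]_m$ for solutions of
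\begin{equation}\label{eq:lin}
\dd_tz+\veps^{-1}\A z-\Delta z=\PP\dive F\,.
\end{equation}
\end{lemma}

\begin{proof}
For $m=0$ we use that $\A$ is skew-adjoint. For $m\ge2$, we apply $\Lambda^m$ to the equation and multiply by $\Lambda^mz$. The Coriolis term in which no derivative falls on $B$ vanishes. Since $\veps^{-1}=K^3$, the other ones are bounded by
\[
CK^{3-2m}\|z\|_{H^{m-1}}\|z\|_{H^m}\le C\,\|z\|_{H^1}^{3/m}\bigl(K^{-m}\|z\|_{H^{m+1}}\bigr)^{2-3/m}\le\frac12\|\nabla\Lambda^mz\|^2+C\|z\|_{H^1}^2\,.
\]
The time integral of the last term is controlled by the case $m=0$. The intermediate derivatives follow by interpolation.
\end{proof}

The non-linear terms are estimated as follows.

\begin{lemma}\label{l:product}
For $m\ge3$ one has
\begin{gather}
S'_m(z)\lesssim E_m(z)^{1/2}S_m(z)^{1/2}\,,\qquad [a\otimes b]_{m-1}\lesssim S_m(a)S'_m(b)+S'_m(a)S_m(b)\,,\label{est:product}\\
K\int_\Omega|\Lambda a|\,|\Lambda^mz|^2\,dx\lesssim\|\Lambda a\|_6\,\|\Lambda^{m-1}z\|_3\,\|\nabla\Lambda^mz\|\,.\label{est:top}
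\end{gather}
Moreover, if $\dive z=0$, then
\begin{equation}\label{est:self}
\bigl|\lan\Lambda^m(z\cdot\nabla z),\Lambda^mz\ran\bigr|\lesssim\|\Lambda z\|_6\,\|\Lambda^{m-1}z\|_3\,\|\nabla\Lambda^mz\|\,.
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:GN}, and from H\"older's inequality for the term without derivatives. The second one is Leibniz's rule: the factor with fewer derivatives is placed in $L^3_IL^6$, the other one in $L^6_IL^3$. Estimate \eqref{est:top} follows from H\"older's inequality and \eqref{eq:GN}. In \eqref{est:self}, the term with $m+1$ derivatives on one factor vanishes. By \eqref{eq:Moser}, the remaining ones are bounded by $CK\|\Lambda z\|_6\|\Lambda^mz\|_{12/5}^2$, and we use \eqref{eq:GN} again.
\end{proof}

\subsection{Dispersion of the inertial waves}

We now study the group $e^{-\tau\A}=e^{i\tau G}$, where $\tau$ is the fast time $t/\veps$. In this paragraph $h=1/k$, and $\Op$ is the semiclassical quantization recalled in the appendix.

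For $\xi\ne0$, let $\pi_\pm(\xi)$ be the spectral projections of the Hermitian matrix $w\mapsto i|\xi|^{-1}\xi\times w$ for the eigenvalues $\pm1$. Their sum is the symbol $\PP(\xi)$ of $\PP$. Define
\[
p(x,\xi):=\frac{B(x)\cdot\xi}{|\xi|}\,.
\]
If $w\perp\xi$, then $\PP(\xi)(B\times w)=p\,|\xi|^{-1}\xi\times w$. Therefore, for every scalar symbol $a\in C_c^\infty(\Omega\times(\R^3\setminus\{0\}))$,
\begin{equation}\label{eq:symbol}
\Op(a\pi_\pm)\,G=\pm\Op(p\,a\,\pi_\pm)+O(h)
\end{equation}
as operators from $H$ to $L^2$. So there are two branches of waves, with frequencies $\pm p$.

Let $\alpha$ be the angle between $B(x)$ and $\xi$. In the orthonormal frame of spherical coordinates around $B(x)$, we have
\[
\dd_\xi^2p=\frac{|B|}{|\xi|^2}\begin{pmatrix}0&\sin\alpha&0\\ \sin\alpha&-\cos\alpha&0\\0&0&-\cos\alpha\end{pmatrix}.
\]
By \eqref{hyp:B}, this matrix has \emph{rank at least two everywhere}. It has \emph{rank three} on the open set
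\[
\mathcal G:=\bigl\{(x,\xi)\;\big|\;0<|p(x,\xi)|<|B(x)|\bigr\}\,.
\]

\begin{prop}\label{p:strichartz}
For all dyadic $k$ and all $f\in H$,
\begin{equation}\label{est:str}
\|P_ke^{-\tau\A}f\|_{L^3([-k,k];L^6)}\lesssim k\,\|f\|\,,\qquad \|P_ke^{-\tau\A}f\|_{L^3([-k,k]\times\Omega)}\lesssim k^{2/3}\|f\|\,.
\end{equation}
If $a\in C_c^\infty(\mathcal G)$, then
\begin{equation}\label{est:str-gen}
\|\Op(a\pi_\pm)e^{-\tau\A}f\|_{L^3([-k,k]\times\Omega)}\le C_a\,k^{7/12}\|f\|\,.
\end{equation}
\end{prop}

\begin{proof}
For bounded $k$ we use Bernstein's inequality. For large $k$, we have $P_k=\sum_\pm\Op(\vphi\pi_\pm)$ on $H$. By a partition of unity, it is enough to estimate $Z(\tau):=\Op(a\pi_\pm)e^{-\tau\A}f$ when $a$ is supported close to a point where $\dd_\xi^2p$ has rank at least $r$. Here $r=2$ in general, and $r=3$ for \eqref{est:str-gen}.

Let $\wt a$ equal $1$ near the support of $a$, with a slightly larger support. Let $q\in C_c^\infty$ be real and equal to $\pm p$ near the support of $\wt a$, and let $Q$ be the self-adjoint part of $\Op(q)$. By \eqref{eq:symbol},
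\begin{equation}\label{eq:Z}
\|\dd_\tau Z-iQZ\|\lesssim h\,\|f\|\,.
\end{equation}
Moreover, $Z-\Op(\wt a)Z$ is $O(h^\infty)\|f\|$ in every Sobolev space.

We interpolate the dispersive estimate of Lemma \ref{l:disp} with the $L^2$ bound. For $|\tau|\le2c/h$, with $c$ small, the operator $\Op(\wt a)e^{i\tau Q}\Op(\wt a)^*$ has norm
\[
\lesssim h^{-2}|\tau|^{-2/3}\ \mbox{ from }L^{6/5}\mbox{ to }L^6\ \ (r=2)\,,\qquad
\lesssim h^{-1}(1+|\tau|)^{-1/2}\ \mbox{ from }L^{3/2}\mbox{ to }L^3\ \ (r=3)\,.
\]
We apply the $TT^*$ argument on $|\tau|\le c/h$. In the first case, the Hardy-Littlewood-Sobolev inequality shows that $\Op(\wt a)e^{i\tau Q}$ maps $L^2$ to $L^3_\tau L^6$ with norm $O(h^{-1})$. In the second case, $(1+|\tau|)^{-1/2}$ has norm $O(h^{-1/6})$ in $L^{3/2}([-2c/h,2c/h])$. By Young's inequality, $\Op(\wt a)e^{i\tau Q}$ then maps $L^2$ to $L^3_\tau L^3$ with norm $O(h^{-7/12})$.

The error in \eqref{eq:Z} has integral $O(\|f\|)$ over $|\tau|\le c/h$. So Duhamel's formula gives the same bounds for $Z$. As $e^{-\tau\A}$ is unitary, we can cover $[-k,k]$ by a bounded number of such intervals. This proves \eqref{est:str-gen} and the first estimate in \eqref{est:str}. The second one follows by interpolation with the bound $k^{1/3}\|f\|$ in $L^3([-k,k];L^2)$.
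\end{proof}

\subsection{Space-time bounds}

We transfer these estimates to the viscous equation, first on short time intervals. The quantity $\wt z_k$, a slight enlargement of $\|z_k\|$, is defined in \eqref{eq:tilde}.

\begin{lemma}\label{l:window}
Let $z$ solve \eqref{eq:lin} on an interval $J$ with $|J|\le k\veps$. Set
\[
e_k(J):=\bigl(1+k^2|J|\bigr)\Bigl(\frac1{|J|}\int_J\wt z_k^{\,2}\,dt\Bigr)^{1/2}+k\,|J|^{1/2}\,\|F_k\|_{L^2(J\times\Omega)}\,.
\]
Then
\begin{equation}\label{est:window}
\sup_J\|z_k\|\lesssim e_k(J)\,,\qquad\|z_k\|_{L^3_JL^6}\lesssim\mu_k\,e_k(J)\,.
\end{equation}
\end{lemma}

\begin{proof}
The block $z_k$ solves
\[
\dd_tz_k+\veps^{-1}\A z_k=\Delta z_k+\PP\dive F_k+\veps^{-1}[\A,P_k]z\,.
\]
By \eqref{eq:comm} and $|J|\le k\veps$, the right-hand side has norm $\lesssim e_k(J)$ in $L^1_JL^2$. There is also a time $t_*\in J$ with $\|z_k(t_*)\|\le e_k(J)$. Duhamel's formula from $t_*$ gives the first bound. For the second, we apply to that formula the three blocks closest to $P_k$, whose sum leaves $z_k$ unchanged, and we use \eqref{est:str}. The change of variable $t=\veps\tau$ turns the factor $k$ into $\veps^{1/3}k=\mu_k$.
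\end{proof}

The next proposition is the main linear estimate.

\begin{prop}\label{p:S}
Let $2\le m\le6$, and let $z$ solve \eqref{eq:lin} on $I$. Then
\begin{equation}\label{est:S}
S_m(z)\lesssim E_m(z)+E_m(z)^{1/2}\,[F]_{m-1}^{1/2}\,.
\end{equation}
Moreover, set $a_k:=\sup_I\wt z_k$ and $d_k:=k\|\wt z_k\|_{L^2(I)}$. For all $\theta\in\,]0,1]$,
\begin{equation}\label{est:dyadic}
\|z_k\|_{L^3_IL^6}\lesssim(1+\mu_k)\Bigl(\theta^{-1/3}\,a_k^{1/3}(a_k+d_k)^{2/3}+\theta^{1/2}\,[F_k]_0\Bigr)\,.
\end{equation}
\end{prop}

\begin{proof}
Let $\ell_k:=\theta\min(k\veps,k^{-2})$. If $|I|\ge\ell_k$, we cut $I$ into intervals $J$ of length between $\ell_k/2$ and $\ell_k$, which we call $k$-intervals. On them $k^2|J|\le\theta$, so
\begin{equation}\label{est:e}
e_k(J)\lesssim a_k+k\ell_k^{1/2}[F_k]_0\,,\qquad\sum_Jk^2|J|\,e_k(J)^2\lesssim d_k^2+\theta^2[F_k]_0^2\,.
\end{equation}
Summing the cubes of \eqref{est:window}, and treating the two terms of $e_k(J)$ separately, we get
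\[
\|z_k\|_{L^3_IL^6}\lesssim\mu_k(k^2\ell_k)^{-1/3}a_k^{1/3}d_k^{2/3}+\mu_k\,k\ell_k^{1/2}[F_k]_0\,.
\]
Since $k^2\ell_k=\theta\min(\mu_k^3,1)$, this gives \eqref{est:dyadic}. If $|I|<\ell_k$, we apply \eqref{est:window} with $J=I$ and find
\begin{equation}\label{est:short}
\|z_k\|_{L^3_IL^6}\lesssim\mu_k\bigl(a_k+\theta^{1/2}[F_k]_0\bigr)\,,
\end{equation}
which also gives \eqref{est:dyadic}.

Write $E=E_m(z)$, $\Phi=[F]_{m-1}$ and $Y:=\theta^{-1/2}E+\theta^{1/2}\Phi$. We claim that $S_m(z)\lesssim Y$. Estimate \eqref{est:S} then follows on taking $\theta=\min(1,E/\Phi)$.

For $k>K$ we have $a_k+d_k\lesssim\mu_k^{-m}E$. So \eqref{est:dyadic} gives
\[
\mu_k^{m-2}\|z_k\|_{L^3_IL^6}\lesssim\theta^{-1/3}\mu_k^{-1}E+\theta^{1/2}\mu_k^{m-1}[F_k]_0\,.
\]
The $\ell^2$ norm of the right-hand side is $\lesssim Y$. By \eqref{eq:LP} and Minkowski's inequality, these frequencies contribute $\lesssim Y$ to $S_m(z)$.

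For the frequencies $k\le K$, derivatives $\Lambda$ are harmless by Bernstein's inequality. Those with $\ell_k>|I|$ contribute $\lesssim Y$, by \eqref{est:short} and $\sum_{k\le K}\mu_k\le2$. Let $z^\flat$ be the sum of the remaining blocks. By \eqref{eq:LP},
\[
\|z^\flat\|_6^3\lesssim\Bigl(\sum_k\|z_k\|_6^2\Bigr)^{3/2}\lesssim\sum_{j\le k}\|z_k\|_6^2\,\|z_j\|_6\,.
\]
A $k$-interval $J$ is a union of $O(k/j)$ intervals of length at most $\ell_j$. On each of them $e_j\lesssim Y$. Hence
\[
\|z_j\|_{L^3_JL^6}\lesssim(k/j)^{1/3}\mu_j\,Y=(j/k)^{2/3}\mu_k\,Y\,.
\]
We sum over $j$. Then we use $\mu_k^3\lesssim\theta^{-1}k^2|J|$ and \eqref{est:e}, to obtain
\[
\|z^\flat\|_{L^3_IL^6}^3\lesssim Y\sum_k\sum_J\mu_k^3\,e_k(J)^2\lesssim\theta^{-1}Y\,(E+\theta\Phi)^2=Y^3\,.\qedhere
\]
\end{proof}

Let $u$ be a smooth solution of \eqref{eq:NS} and $3\le m\le6$. By \eqref{est:S} and \eqref{est:product}, we have $S_m\lesssim E_m+E_m^{3/4}S_m^{3/4}$. Therefore, with no smallness assumption,
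\begin{equation}\label{est:S-NS}
S_m(u)\lesssim E_m(u)+E_m(u)^3\,.
\end{equation}

\subsection{A stability estimate}

\begin{prop}\label{p:stab}
For every $A>0$ there exist $\eta_0,C_0>0$, independent of $\veps$ and $I$, with the following property. Let $a$ be a smooth divergence-free field on $I\times\Omega$ such that
\[
X_4(a)\le A\,,\qquad \dd_ta+\veps^{-1}\A a-\Delta a+\PP\dive(a\otimes a)=\PP\dive\mathcal R\,.
\]
Let $u$ be the strong solution of \eqref{eq:NS} starting from $u(t_0)\in H\cap H^3$, and suppose that
\[
d:=|u(t_0)-a(t_0)|_3+[\mathcal R]_3\le\eta_0\,.
\]
Then $u$ exists on $I$, and $X_3(u-a)\le C_0\,d$.
\end{prop}

\begin{proof}
The difference $w=u-a$ solves
\[
\dd_tw+\veps^{-1}\A w-\Delta w=-\PP\bigl(a\cdot\nabla w+w\cdot\nabla a+w\cdot\nabla w+\dive\mathcal R\bigr)\,.
\]
We work on a subinterval where $u$ exists. There we set $\sigma:=S_4(a)+S_4'(a)$ and $X:=X_3(w)$, and we recall that $S_3'(w)\lesssim X$. We apply \eqref{est:energy} with $m=3$.

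At order zero, the only non-vanishing transport term is $\lan w\cdot\nabla a,w\ran$. It is bounded by $C\|a\|_6\|w\|_3\|\nabla w\|$, so it contributes $\lesssim\sigma X^2$.

At order three, $w\cdot\nabla w$ contributes $\lesssim X^3$ by \eqref{est:self}. The term $a\cdot\nabla\Lambda^3w$ contributes nothing. The term $\Lambda^3w\cdot\nabla a$ contributes $\lesssim\sigma X^2$ by \eqref{est:top}. Since $a$ and $w$ are divergence-free, all the other transport terms are divergences of products $\Lambda^ia\,\Lambda^{3-i}w$, with $i=1,2,3$. In $L^2_{t,x}$, such a product is bounded by $S_4(a)S_3'(w)$ if $i\le2$, and by $S_4'(a)S_3(w)$ if $i=3$. So these terms contribute $\lesssim\sigma X^2$ too.

Let $d'$ be the analogue of $d$ on the subinterval. We have shown that
\[
E_3(w)\lesssim d'+(\sigma+X)^{1/2}X\,.
\]
By \eqref{est:S} and \eqref{est:product}, we also have $S_3(w)\lesssim E_3(w)+d'+(\sigma+X)X$. If $\sigma$ and $d'$ are below a fixed constant, a continuity argument gives $X\lesssim d'$. In particular the $H^3$ norm of $u$ stays finite.

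The quantity $\sigma$ is made of $L^3$ and $L^6$ norms in time, and it is $\lesssim A$ on $I$. So $I$ splits into a number of intervals, depending only on $A$ and the fixed parameters, on which $\sigma$ is small. We conclude by iteration.
\end{proof}

\section{Data in the point spectral subspace}\label{s:point}

From now on we omit the index $\veps$. In this section and the next one, $o(1)$ denotes a quantity which tends to $0$ with $\veps$, the other parameters being fixed.

\begin{prop}\label{p:point}
Let $f\in H_{\rm p}$. For small $\veps$, the solution $U$ of \eqref{eq:NS} with datum $\Pi f$ exists on $[0,T]$. On this interval,
\[
X_6(U)\le C(T,\|f\|)\,,\qquad\sup_{t}\|\Lambda U(t)\|=o(1)\,.
\]
\end{prop}

\begin{proof}
Let $C_*=C_1(1+\|f\|)$, where $C_1$ will be fixed in Step 3. Let $I=[0,T_\veps]$ be the largest subinterval of $[0,T]$ on which $U$ exists and $E_6(U)\le C_*$. By \eqref{est:S-NS} and \eqref{est:product}, on $I$ we have
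\begin{equation}\label{est:boot}
X_6(U)+[U\otimes U]_5\le C(C_*)\,.
\end{equation}
Set $f(\sigma):=e^{-\sigma\A}f$. Since $f$ is a limit of finite sums of eigenvectors, the orbit $\mathcal O=\{f(\sigma)\,|\,\sigma\in\R\}$ is relatively compact in $H$.

The operators $\Pi-{\rm Id}$, $\Lambda\Pi$ and $K[\A,\Pi]$ are uniformly bounded on $H$, by \eqref{eq:comm} for the last one. They tend to $0$ on smooth fields. Hence
\begin{equation}\label{est:orbit}
\sup_{g\in\mathcal O}\Bigl(\|\Pi g-g\|+\|\Lambda\Pi g\|+K\|[\A,\Pi]g\|\Bigr)=o(1)\,.
\end{equation}

\medbreak\noindent\emph{Step 1: short times.} Fix $L\ge1$. We claim that
\begin{equation}\label{est:initial}
\|U(t)-f(t/\veps)\|+\|\Lambda U(t)\|=o(1)\qquad\mbox{uniformly for }\ t\le\min(T_\veps,LK^{-2})\,.
\end{equation}
Let $\phi(t):=\Pi f(t/\veps)$. Then
\[
\frac d{dt}\lan U,\phi\ran=K^3\bigl\lan U,[\A,\Pi]f(t/\veps)\bigr\ran+\lan U\otimes U-\nabla U,\nabla\phi\ran\,.
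\]
Over a time $LK^{-2}$, the first term has integral $o(1)$ by \eqref{est:orbit}. So does the second, by \eqref{est:boot} and because the $L^2_{t,x}$ norm of $\nabla\phi$ is at most $L^{1/2}\sup\|\Lambda\phi\|$. Thus $\lan U(t),\phi(t)\ran=\|f\|^2+o(1)$. Both $U(t)$ and $\phi(t)$ have norm at most $\|f\|$, so $\|U-\phi\|=o(1)$. Interpolating with the bound on $|U-\phi|_6$, we get $\|\Lambda(U-\phi)\|=o(1)$. Now \eqref{est:initial} follows from \eqref{est:orbit}.

\medbreak\noindent\emph{Step 2: almost periods.} For $\beta>0$, define
\[
\mathcal P:=\bigl\{\sigma\in\R\;\big|\;\|f(\sigma)-f\|\le\beta\bigr\}\,.
\]
Cover $\mathcal O$ by $n=n(\beta)$ balls of radius $\beta$ centered at points $f(\sigma_i)$. The group is unitary, so $\R=\bigcup_i(\sigma_i+\mathcal P)$. For small $\veps$, the set $\mathcal P\cap[0,LK]$ therefore has measure at least $LK/(2n)$. Equivalently, the set
\[
\mathcal T:=\veps\mathcal P\cap[0,LK^{-2}]
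\]
has measure at least $LK^{-2}/(2n)$.

Suppose that $T_\veps>LK^{-2}$, and let $s\in\mathcal T$. By Step 1, $\|U(s)-U(0)\|\le\beta+o(1)$. By interpolation with \eqref{est:boot},
\[
|U(s)-U(0)|_3\le C(C_*)\,\beta^{1/2}+o(1)\,.
\]
The equation is autonomous. For small $\beta$ we may thus apply Proposition \ref{p:stab} on $[0,T_\veps-s]$, with $a=U$ and $u=U(s+\cdot)$. This gives
\[
\|\Lambda U(t)\|\le\|\Lambda U(t-s)\|+C(C_*)\,\beta^{1/2}+o(1)\qquad\mbox{for }\ t\in[LK^{-2},T_\veps]\,,\ s\in\mathcal T\,.
\]
By \eqref{eq:energy}, $\int_I\|\Lambda U\|^2dt\le K^{-2}\|f\|^2/2$. So, for each such $t$, we can choose $s\in\mathcal T$ with $\|\Lambda U(t-s)\|^2\le n\|f\|^2/L$. Together with Step 1, which also covers the case $T_\veps\le LK^{-2}$, we obtain
\[
\limsup_{\veps\to0}\;\sup_I\|\Lambda U\|\le C(C_*)\,\beta^{1/2}+\bigl(n(\beta)/L\bigr)^{1/2}\|f\|\,.
\]
We let $L\to+\infty$, and then $\beta\to0$. Hence $\sup_I\|\Lambda U\|=o(1)$.

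\medbreak\noindent\emph{Step 3: closing the estimate.} We first show that $\|\Lambda U\|_{L^3_IL^6}=o(1)$. This norm is $\lesssim\sum_k\mu_k\|U_k\|_{L^3_IL^6}$. Fix $\delta>0$. The terms with $\mu_k\notin[\delta,1/\delta]$ contribute $\lesssim\delta\,S_6(U)$. The number of the remaining terms depends only on $\delta$. For each of them, $a_k=o(1)$ by Step 2. So \eqref{est:dyadic} bounds it by $o(1)+C(C_*,\delta)\theta^{1/2}$. We let $\veps$, $\theta$ and $\delta$ tend to $0$, in this order.

Now \eqref{est:energy} and \eqref{est:self} give
\[
E_6(U)^2\le C\|f\|^2+C\,\|\Lambda U\|_{L^3_IL^6}\,S_6'(U)\,E_6(U)=C\|f\|^2+o(1)\,,
\]
where $C$ does not depend on $C_*$. If $C_1$ is large enough, then $E_6(U)\le C_*/2$ on $I$ for small $\veps$. By maximality, $T_\veps=T$.
\end{proof}

\section{General data: the continuous spectrum}\label{s:general}

Throughout this section $I=[0,T]$, and $v$ is the solution of \eqref{eq:v}. By Lemma \ref{l:energy} and Proposition \ref{p:S},
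\begin{equation}\label{est:v}
E_m(v)\lesssim\|f_{\rm c}\|\quad\mbox{for every }m\,,\qquad\qquad X_6(v)\lesssim\|f_{\rm c}\|\,.
\end{equation}
We measure the concentration of the spectral measure of $f\in H$ by
\[
\cc_\delta(f):=\sup_{\lambda\in\R}\bigl\|\mathbf 1_{[\lambda-\delta,\lambda+\delta]}(G)f\bigr\|\,.
\]
A finite measure without atoms gives uniformly small mass to short intervals. Hence $\cc_\delta(f_{\rm c})\to0$ as $\delta\to0$.

\subsection{A refined dispersive estimate}

\begin{prop}\label{p:refined}
There is a constant $C$ such that, for all $0<\delta<\min|B|/4$, all $k\ge2$ and all $f\in H$,
\[
k^{-2/3}\,\|P_ke^{-\tau\A}f\|_{L^3([-k,k]\times\Omega)}\le C\,\cc_\delta(f)^{1/3}\|f\|^{2/3}+C_\delta\,k^{-1/12}\|f\|\,.
\]
\end{prop}

\begin{proof}
We first derive a functional calculus from \eqref{eq:symbol}. For $\sigma\in\R$, the derivative with respect to $\sigma'\in[0,\sigma]$ of $\Op(ae^{\pm i(\sigma-\sigma')p}\pi_\pm)e^{i\sigma'G}$ is $O(h(1+|\sigma|)^N)$, for some $N$. Hence
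\[
\Op(a\pi_\pm)e^{i\sigma G}=\Op(ae^{\pm i\sigma p}\pi_\pm)+O\bigl(h(1+|\sigma|)^{N+1}\bigr)\,.
\]
By Fourier inversion, for $g\in C_c^\infty(\R)$,
\begin{equation}\label{eq:calculus}
\Op(a\pi_\pm)\,g(G)=\Op\bigl(a\,g(\pm p)\,\pi_\pm\bigr)+O(h)\,.
\end{equation}

Let $\lambda_i:=i\delta/4$, for integers $i\ge1$. Take a finite smooth partition of unity $(\psi_i)$ on $\Omega$, with bounded overlap, such that $0\le\psi_i\le1$ and $\bigl||B|-\lambda_i\bigr|\le\delta/4$ on the support of $\psi_i$. Define
\[
f^0:=\mathbf 1_{\{|\lambda|\le\delta\}}(G)f\,,\qquad f^i:=\mathbf 1_{\{||\lambda|-\lambda_i|\le\delta\}}(G)f\,,\qquad r^i:=f-f^0-f^i\,.
\]
With $V(\tau):=P_ke^{-\tau\A}$, we have
\[
Vf=Vf^0+\sum_i\psi_iVf^i+\sum_i\psi_iVr^i\,.
\]
We estimate the three terms in $L^3([-k,k]\times\Omega)$.

By \eqref{est:str}, the first one is $\lesssim k^{2/3}\cc_\delta(f)$, and $\cc_\delta(f)\le\|f\|$. By bounded overlap, the cube of the norm of the second one is
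\[
\lesssim\sum_i\|Vf^i\|_{L^3}^3\lesssim k^2\sum_i\|f^i\|^3\lesssim k^2\,\cc_\delta(f)\,\|f\|^2\,.
\]
These constants do not depend on $\delta$.

For the third term, fix $i$ and let $\Sigma:=\{0,\lambda_i,-\lambda_i\}$. On the support of $\psi_i$, every point outside $\mathcal G$ satisfies ${\rm dist}(p,\Sigma)\le\delta/4$. So we can write $\psi_i(x)\vphi(\xi)=a'+a''$, where $a''\in C_c^\infty(\mathcal G)$ and ${\rm dist}(p,\Sigma)\le\delta/2$ on the support of $a'$. The contribution of $a''$ is at most $C_\delta k^{7/12}\|f\|$, by \eqref{est:str-gen}.

The spectrum of $r^i$ lies at distance at least $\delta$ from $\Sigma$. Thus $r^i=g(G)r^i$ for some $g\in C_c^\infty(\R)$ such that $a'g(\pm p)=0$. By \eqref{eq:calculus}, $\Op(a'\pi_\pm)e^{-\tau\A}r^i$ is $O_\delta(k^{-1})\|f\|$ in $L^2$, uniformly in $\tau$. By \eqref{eq:bern}, its norm in $L^3([-k,k]\times\Omega)$ is at most $C_\delta k^{-1/6}\|f\|$. The number of indices $i$ depends only on $\delta$, and the proposition follows.
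\end{proof}

\subsection{Decay of the linear part}

Viscosity does not commute with $G$. Still, it cannot concentrate the spectral measure.

\begin{lemma}\label{l:conc}
One has
\[
\lim_{\delta\to0}\;\limsup_{\veps\to0}\;\sup_{t\in I}\Bigl(\cc_\delta\bigl(v(t)\bigr)+\cc_\delta\bigl(K^{-2}\Delta v(t)\bigr)\Bigr)=0\,.
\]
\end{lemma}

\begin{proof}
Let $g$ be a polynomial. The operator $G-i\veps\Delta=i\veps(\veps^{-1}\A-\Delta)$ commutes with equation \eqref{eq:v}, so $g(G-i\veps\Delta)v$ is a solution of it. The operator $G$ is bounded for each norm $|\cdot|_m$, uniformly in $\veps$, and $\veps\Delta=K^{-1}\cdot K^{-2}\Delta$. By \eqref{est:v}, it follows that
\[
\sup_I\bigl|g(G-i\veps\Delta)v-g(G)v\bigr|_2=o(1)\,.
\]
Next, $|g(G)\Pi f_{\rm c}|_2\to\|g(G)f_{\rm c}\|$: this is clear for smooth $f_{\rm c}$, and follows in general by density. Finally, $[K^{-2}\Delta,g(G)]v=O(K^{-1})$ in $L^\infty_IL^2$. Lemma \ref{l:energy} with $m=2$ therefore gives
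\[
\limsup_{\veps\to0}\;\sup_I\Bigl(\|g(G)v\|+\|g(G)K^{-2}\Delta v\|\Bigr)\le C\,\|g(G)f_{\rm c}\|\,,
\]
with $C$ independent of $g$. By uniform approximation on the spectrum of $G$, this holds for all continuous $g$.

Choose finitely many continuous functions with values in $[0,1]$, each supported in an interval of radius $4\delta$. We arrange that every interval of radius $\delta$ which meets the spectrum lies in a set where one of them equals $1$. The $\limsup$ in the statement is then at most $C\cc_{4\delta}(f_{\rm c})$, which tends to $0$.
\end{proof}

\begin{lemma}\label{l:rage}
The following two properties hold.
\begin{itemize}
\item[(i)] $v\to0$ in $L^2_IL^2$.
\item[(ii)] Given $M\ge1$ and $\gamma>0$, there is $k_0$ such that, for small $\veps$,
\[
\|v_k\|_{L^3(J\times\Omega)}\le\gamma\,\veps^{1/3}k^{2/3}
\]
for all $k\in[k_0,MK]$ and all intervals $J\subset I$ with $|J|\le k\veps$.
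\end{itemize}
\end{lemma}

\begin{proof}
Both parts rely on Duhamel's formula
\begin{equation}\label{eq:duh}
v(t)=e^{-(t-t_*)\A/\veps}v(t_*)+K^2\int_{t_*}^te^{-(t-s)\A/\veps}\,K^{-2}\Delta v(s)\,ds\,.
\end{equation}

For (i) we use the argument of Wiener which underlies the RAGE theorem. Let $z,\phi\in H$. The function $\tau\mapsto\lan e^{-\tau\A}z,\phi\ran$ is the Fourier transform of a complex measure $\rho$. For every interval $\Theta$, we have $|\rho|(\Theta)\le\|\mathbf 1_\Theta(G)z\|\,\|\mathbf 1_\Theta(G)\phi\|$. We bound the indicator function of $[0,L]$ by a Fej\'er kernel, and partition $\R$ into intervals $\Theta$ of length $1/L$. This gives
\[
\frac1L\int_0^L|\lan e^{-\tau\A}z,\phi\ran|^2\,d\tau\lesssim\sum_\Theta|\rho|(\Theta)^2\le\cc_{1/L}(z)^2\,\|\phi\|^2\,.
\]
On a time interval of length $L\veps$, the integral term in \eqref{eq:duh} is $O(L/K)$ in $L^2$. Cutting $I$ into such intervals, we find
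\[
\int_I|\lan v,\phi\ran|^2\,dt\lesssim\sup_I\cc_{1/L}(v)^2\,\|\phi\|^2+o(1)\,.
\]
We let $\veps\to0$ and then $L\to+\infty$. By Lemma \ref{l:conc}, every Fourier coefficient of $v$ tends to $0$ in $L^2(I)$. Since $v$ is bounded in $L^2_IH^1$, property (i) follows.

For (ii), let $t_*$ be the left endpoint of $J$, and note that $K^2|J|\le M$. We apply Proposition \ref{p:refined} and Minkowski's inequality to \eqref{eq:duh}. By \eqref{est:v},
\[
\veps^{-1/3}k^{-2/3}\|v_k\|_{L^3(J\times\Omega)}\le CM\sup_I\bigl(\cc_\delta(v)+\cc_\delta(K^{-2}\Delta v)\bigr)^{1/3}+C_\delta M\,k^{-1/12}\,.
\]
We choose $\delta$ by Lemma \ref{l:conc}, and then $k_0$.
\end{proof}

\subsection{The non-linear interactions}

Let $U$ be the solution with datum $\Pi f_{\rm p}$, given by Proposition \ref{p:point}. Define $y$ by
\begin{equation}\label{eq:y}
\dd_ty+\veps^{-1}\A y-\Delta y=-\PP\dive F\,,\qquad y(0)=0\,,\qquad F:=v\otimes v+v\otimes U+U\otimes v\,.
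\end{equation}
By \eqref{est:product}, $[F]_5$ is bounded. Hence $X_5(y)$ is bounded, by Lemma \ref{l:energy} and Proposition \ref{p:S}. We do not show that $F$ is small, but only that its effect is small.

\begin{prop}\label{p:y}
One has $X_4(y)=o(1)$.
\end{prop}

\begin{proof}
It is enough to prove that $E_0(y)=o(1)$. Indeed, interpolation with $E_5(y)$ then gives $E_4(y)=o(1)$, and \eqref{est:S} gives $S_4(y)=o(1)$. By \eqref{est:energy}, we must show that
\begin{equation}\label{eq:goal}
\int_I|\lan v\otimes b,\nabla y\ran|\,dt=o(1)\qquad\mbox{for }\ b\in\{v,U\}\,,
\end{equation}
and the same with $b\otimes v$, for which the proof is identical. Each of $v$, $U$, $y$ is bounded in $X_5$, and solves \eqref{eq:lin} with a tensor bounded in $L^2(I\times\Omega)$. Below, constants may depend on these bounds.

Fix $M\ge1$. We first discard the blocks of frequency greater than $MK$ in the three factors. By H\"older's inequality in $L^3_IL^6\times L^6_IL^3\times L^2_IL^2$, and since we control one more derivative $\Lambda$ in each of these norms, the error is $O(1/M)$.

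We expand the rest into the terms $\int_I|\lan v_{k_1}\otimes b_{k_2},\nabla y_{k_3}\ran|\,dt$. Call $j\le k'\le k\le MK$ the three frequencies in increasing order. The term vanishes unless $k'\ge k/8$. By Bernstein's inequality, the gradient costs at most a factor $Ck$.

For each of the three functions we use the quantities $e_l(J)$ of Lemma \ref{l:window}, with $l\le MK$ dyadic and $|J|\le l\veps$. Since $l^2|J|\le M^3$, we have
\begin{equation}\label{est:eM}
e_l(J)\le C_M\,,\qquad\qquad\sum_l\sum_Jl^2|J|\,e_l(J)^2\le C_M\,.
\end{equation}
In the second bound, the inner sum runs over any partition of $I$ into such intervals, which may depend on $l$. We fix a large $D$ and distinguish three cases.

\medbreak\noindent\emph{Separated frequencies: $j<k/D$.} We cut $I$ into intervals $J$ of length between $k\veps/16$ and $k\veps/8$. Each $J$ is a union of $O(k/j)$ intervals of length at most $j\veps$. By \eqref{est:window}, the factor of frequency $j$ has norm at most $C_M(j/k)^{2/3}\mu_k$ in $L^3_JL^6$. By \eqref{est:window} and interpolation, the factor of frequency $k'$ has norm $\lesssim\mu_k^{1/2}e_{k'}(J)$ in $L^6_JL^3$. The factor of frequency $k$ has norm $\lesssim|J|^{1/2}e_k(J)$ in $L^2_JL^2$. Since $\mu_k^3\lesssim k^2|J|$, the term is at most
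\[
C_M\,(j/k)^{2/3}\sum_Jk^2|J|\,e_{k'}(J)\,e_k(J)\,.
\]
We sum over $j$, and then use the Cauchy-Schwarz inequality and \eqref{est:eM}. These terms contribute at most $C_MD^{-2/3}$.

\medbreak\noindent\emph{Comparable high frequencies: $j\ge k/D$ and $j\ge k_0$.} Here $k_0$ is given by Lemma \ref{l:rage}(ii), for some $\gamma>0$. We cut $I$ into intervals $J$ of length between $j\veps/2$ and $j\veps$, and we place the three factors in $L^3(J\times\Omega)$. The norm of $v_{k_1}$ is at most $\gamma\,\veps^{1/3}k^{2/3}$. By \eqref{est:window} and interpolation between $L^3_JL^6$ and $L^3_JL^2$, the norms of $b_{k_2}$ and $y_{k_3}$ are $\lesssim\veps^{1/3}k^{2/3}e_{k_i}(J)$, for $i=2,3$. So the term is at most
\[
C\gamma\sum_J\veps k^3\,e_{k_2}(J)\,e_{k_3}(J)\le C_D\,\gamma\sum_Jk^2|J|\,e_{k_2}(J)\,e_{k_3}(J)\,.
\]
By \eqref{est:eM}, these terms contribute at most $C_{M,D}\,\gamma$.

\medbreak\noindent\emph{Low frequencies.} In the remaining terms $k\le Dk_0$. By Bernstein's inequality and Lemma \ref{l:rage}(i), they contribute at most
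\[
C_{D,k_0}\,\|v\|_{L^2_IL^2}\,\|b\|_{L^\infty_IL^2}\,\|y\|_{L^2_IL^2}=o(1)\,.
\]

The $\limsup$ of the integral in \eqref{eq:goal} is therefore at most $C/M+C_MD^{-2/3}+C_{M,D}\,\gamma$. We let $\gamma\to0$, then $D\to+\infty$, and then $M\to+\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{th:structure}}

We may assume that $T\ge1$. Set $a:=U+v+y$. By Proposition \ref{p:point}, estimate \eqref{est:v} and Proposition \ref{p:y}, the norm $X_4(a)$ is bounded for small $\veps$ in terms of $T$ and $\|f_{\rm p}+f_{\rm c}\|$. By \eqref{eq:y}, the field $a$ satisfies the equation of Proposition \ref{p:stab} with
\[
\mathcal R=y\otimes(U+v)+(U+v)\otimes y+y\otimes y\,.
\]
By \eqref{est:product} and Proposition \ref{p:y}, $[\mathcal R]_3=o(1)$.

At the initial time, $u_{0,\veps}-a(0)\to0$ in $L^2$. We also have $\|\Lambda^3u_{0,\veps}\|\le\veps\|u_{0,\veps}\|_{H^3}\to0$ by \eqref{hyp:data}, and $\|\Lambda^3\Pi(f_{\rm p}+f_{\rm c})\|\to0$ by dominated convergence. Hence $|u_{0,\veps}-a(0)|_3=o(1)$. By Proposition \ref{p:stab}, the solution $u$ exists on $[0,T]$ for small $\veps$, and
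\begin{equation}\label{est:final}
X_3(u-U-v)=o(1)\,.
\end{equation}
This gives (a) and (c). Property (b) is contained in Proposition \ref{p:point} and Lemma \ref{l:rage}. \qed

\section{Large times}\label{s:large}

It remains to continue the solution beyond a time $T$ independent of $\veps$. Some care is needed, because the mean velocity is not dissipated directly, and a variable $B$ couples it to the other modes.

\subsection{Decay towards a uniform flow}

Let $\mathcal C$ be the space of constant fields $e$ such that $\A^ne$ is constant for all $n\ge0$. It is invariant under $\A$, and so is its orthogonal complement. Let $u$ be a strong solution, and let $c(t)$ be the orthogonal projection of $u(t)$ onto $\mathcal C$. Projecting \eqref{eq:NS}, we get $\dd_tc+\veps^{-1}\A c=0$. Thus $c$ is itself a solution of \eqref{eq:NS}, and $\|c\|$ is constant. By \eqref{eq:energy}, $\|u-c\|^2=\|u\|^2-\|c\|^2$ is non-increasing.

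\begin{lemma}\label{l:decay}
For all $R,\beta>0$ there exist $T\ge1$ and $\veps_1>0$ with the following property. If $\veps\le\veps_1$, $\|u_0\|\le R$ and the strong solution exists on $[0,T]$, then $\|u(T)-c(T)\|\le\beta$.
\end{lemma}

\begin{proof}
Otherwise, there are solutions $u_n$ with $\veps_n\to0$, and times $T_n\to+\infty$, such that $\|u_n-c_n\|>\beta$ on $[0,T_n]$. By \eqref{eq:energy}, there is an interval $[t_n,t_n+\veps_n]\subset[0,T_n]$ on which the average of $\|\nabla u_n\|^2$ is at most $R^2/T_n$.

Set $w_n(\tau):=(u_n-c_n)(t_n+\veps_n\tau)$ for $\tau\in[0,1]$. Then $\nabla w_n\to0$ in $L^2([0,1]\times\Omega)$, and $\dd_\tau w_n+\A w_n\to0$ in $L^\infty([0,1];H^{-3})$. The spatial means of $w_n$ are uniformly Lipschitz in $\tau$. So a subsequence converges strongly in $L^2([0,1]\times\Omega)$ to a field $e(\tau)$ which is constant in space and solves $\dd_\tau e+\A e=0$.

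Differentiating this equation repeatedly, we see that $e(\tau)\in\mathcal C$. But $e(\tau)$ is also orthogonal to $\mathcal C$. Hence $e=0$, which contradicts $\|w_n\|>\beta$.
\end{proof}

\subsection{Proofs of Theorem \ref{th:main} and Corollary \ref{c:main}}

Suppose that Theorem \ref{th:main} fails. By compactness of $\mathcal K$, there is a sequence $\veps\to0$, with data satisfying \eqref{hyp:data}, for which no solution is global. Let $R$ bound the $L^2$ norms of these data.

On every time interval of length $1$, we have $X_4(c)\le CR$. Let $\eta_0$ and $C_0$ be the constants of Proposition \ref{p:stab} for $A=CR$ and intervals of length at most $1$. We fix $\beta$ so small that, for every field $w$,
\begin{equation}\label{eq:small}
\|w\|\le\beta\quad\mbox{and}\quad\|\Lambda^3w\|\le\beta\qquad\Longrightarrow\qquad|w|_3\le\eta_0\,.
\end{equation}
Let $T$ be given by Lemma \ref{l:decay}. For small $\veps$, the solution exists on $[0,T+1]$, and $E_3(u)$ is bounded there by \eqref{est:final}. Set $w:=u-c$. Then $\|w(t)\|\le\beta$ for all $t\ge T$, as long as $u$ exists.

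On any time interval we have
\begin{equation}\label{est:smoothing}
\int\|\Lambda^3w\|^2\,dt=K^{-2}\int\|\nabla\Lambda^2w\|^2\,dt\le K^{-2}E_3(w)^2\,.
\end{equation}
So, for small $\veps$, there is $t_0\in[T,T+1]$ with $\|\Lambda^3w(t_0)\|\le\beta$. By \eqref{eq:small} and Proposition \ref{p:stab} with $a=c$, the solution exists on $[t_0,t_0+1]$, and $E_3(w)\le C_0\eta_0$ there. By \eqref{est:smoothing}, there is then $t_1\in[t_0+1/2,t_0+1]$ with
\[
\|\Lambda^3w(t_1)\|\le2K^{-1}C_0\eta_0\le\beta\,,
\]
provided $\veps$ is small. This last condition on $\veps$ does not depend on $t_0$. We can thus repeat the argument from $t_1$, and so on indefinitely. The solution is global, a contradiction. Theorem \ref{th:main} is proved.

\medbreak
For Corollary \ref{c:main}, we may assume that $1<s\le3$. The operator $\A$ is bounded on every Sobolev space. By Duhamel's formula and Gronwall's lemma, the semigroup generated by $\Delta-\veps^{-1}\A$ therefore satisfies the smoothing estimates of the heat semigroup on $[0,\veps]$, with constants independent of $\veps$. For $\veps$ small in terms of $R$, the usual fixed point argument shows that the solution exists on $[0,\veps]$, with
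\[
\|u(\veps)\|_{H^s}\le CR\,,\qquad \veps\,\|u(\veps)\|_{H^3}\le CR\,\veps^{(s-1)/2}\,.
\]
We apply Theorem \ref{th:main} to the datum $u(\veps)$, taking for $\mathcal K$ the closed ball of radius $CR$ in $H\cap H^s$. \qed

\appendix
\section{Appendix -- Tools from Fourier and semiclassical analysis}

\paragraph{Littlewood-Paley theory.}
We refer to \cite{BCD}. Let $\chi$ be smooth and radial, with $0\le\chi\le1$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Set $\vphi(\xi)=\chi(\xi)-\chi(2\xi)$. The blocks are $P_1=\chi(D)$ and $P_k=\vphi(D/k)$ for $k=2,4,\dots$ We use Bernstein's inequalities freely, as well as the square function bound
\begin{equation}\label{eq:LP}
\Bigl\|\sum_kz_k\Bigr\|_6^2\lesssim\sum_k\|z_k\|_6^2\,,
\end{equation}
valid for any set of indices. We define
\begin{equation}\label{eq:tilde}
\wt z_k:=\bigl\|\mathbf 1_{\{k/8\le|D|\le8k\}}z\bigr\|+k^{-10}\|z\|\,.
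\end{equation}
Then $\|z_k\|\le\wt z_k$ and $\sum_kk^2\wt z_k^{\,2}\lesssim\|z\|_{H^1}^2$. Moreover,
\begin{equation}\label{eq:comm}
\|[\A,P_k]z\|\lesssim k^{-1}\,\wt z_k\,,\qquad\qquad\|[\A,\Pi]z\|\lesssim K^{-1}\|z\|\,.
\end{equation}
Indeed, $\PP$ commutes with Fourier multipliers, so these are the usual commutator bounds for multiplication by $B$. In the first one, the frequencies of $z$ outside $[k/8,8k]$ contribute $O(k^{-\infty})\|z\|$, because the Fourier coefficients of $B$ decay rapidly.

\paragraph{Gagliardo-Nirenberg inequalities.}
For periodic functions (see \cite{N}), one has
\begin{equation}\label{eq:GN}
\|\nabla g\|_3^2\lesssim\|g\|_6\,\|\nabla^2g\|\,,\qquad\qquad\|\nabla g\|_{12/5}^2\lesssim\|g\|_3\,\|\nabla^2g\|\,.
\end{equation}
If $g$ has mean zero and $0\le i\le n$, interpolation between $L^6$ and $W^{n,12/5}$ gives
\begin{equation}\label{eq:Moser}
\bigl\|\,|\nabla^ig|\,|\nabla^{n-i}g|\,\bigr\|_{12/7}\lesssim\|g\|_6\,\|\nabla^ng\|_{12/5}\,.
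\end{equation}

\paragraph{Semiclassical calculus.}
We refer to \cite{Z}. For $a\in C_c^\infty(\Omega\times\R^3)$, possibly matrix-valued, and $0<h\le1$, we set
\[
\Op(a)f(x):=\sum_\zeta a(x,h\zeta)\,\widehat f(\zeta)\,e^{i\zeta\cdot x}\,,
\]
where $\zeta$ runs over the dual lattice. These operators are uniformly bounded on $L^2$. In $L^2$ operator norm,
\[
\Op(a)\Op(b)=\Op(ab)+O(h)\,,\qquad\Op(a)^*=\Op(a^*)+O(h)\,.
\]
The first formula also holds if $b$ is a smooth function of $x$ alone. The constants involve finitely many derivatives of the symbols. If $\wt a=1$ near the support of $a$, then $\Op(a)-\Op(\wt a)\Op(a)$ is $O(h^\infty)$ from $L^2$ to any Sobolev space. Together with Bernstein's inequality for $\Op(\wt a)$, this gives
\begin{equation}\label{eq:bern}
\|\Op(a)f\|_3\lesssim h^{-1/2}\|\Op(a)f\|+O(h^\infty)\|f\|\,.
\end{equation}

The following dispersive estimate is standard; see \cite{BGT} and Chapter 10 of \cite{Z}. We recall the argument because the Hessian may be degenerate.

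\begin{lemma}\label{l:disp}
Let $q\in C_c^\infty(\Omega\times\R^3)$ be real, and let $Q=\frac12(\Op(q)+\Op(q)^*)$. Suppose that $\dd_\xi^2q(x_0,\xi_0)$ has rank at least $r$. Then $(x_0,\xi_0)$ has a neighbourhood $\mathcal V$ such that, for every $a\in C_c^\infty(\mathcal V)$, there is $c>0$ with
\[
\bigl\|\Op(a)\,e^{i\tau Q}\,\Op(a)^*\bigr\|_{L^1\to L^\infty}\lesssim h^{-3}(1+|\tau|)^{-r/2}\qquad\mbox{for }\ |\tau|\le c/h\,.
\]
\end{lemma}

\begin{proof}
Set $s=h\tau$. For $|s|\le c$, the WKB construction in the quoted references gives the kernel of this operator. In local coordinates, and up to $O(h^\infty)$, it equals
\[
(2\pi h)^{-3}\int e^{i(\Psi(s,x,\xi)-y\cdot\xi)/h}\,b(s,x,y,\xi;h)\,d\xi\,.
\]
The amplitude $b$ is bounded in $C^\infty$, and is supported where $(x,\xi)$ is close to $(x_0,\xi_0)$. The phase solves $\dd_s\Psi=q(x,\nabla_x\Psi)$ with $\Psi(0)=x\cdot\xi$. Hence $\Psi=x\cdot\xi+s\,q(x,\xi)+O(s^2)$ in $C^\infty$, and the exponent is
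\[
i\tau\Bigl(\frac{(x-y)\cdot\xi}{s}+q(x,\xi)+O(s)\Bigr)\,.
\]
After a rotation, the Hessian of $q$ at $(x_0,\xi_0)$ in the first $r$ components of $\xi$ is invertible. If $\mathcal V$ and $c$ are small, the corresponding Hessian of the bracket stays close to this matrix. The stationary phase estimate in these $r$ variables, which is uniform in the linear term, gives the factor $(1+|\tau|)^{-r/2}$. We integrate trivially in the other variables.
\end{proof}

\end{document}
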